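# Minimal diffeomorphisms and minimal flows on Euclidean spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 3$ we construct a $C^\infty$ volume-preserving diffeomorphism of $\mathbb R^n$ all of whose orbits are dense. We also construct a $C^\infty$ diffeomorphism of $S^n$ that fixes any prescribed nonempty finite set and has all other orbits dense. This answers Ulam's question on minimal homeomorphisms of Euclidean spaces in every dimension $n\geq3$. In dimension two the answer is negative, by a theorem of Le Calvez and Yoccoz. For $n\ge4$ we construct complete divergence-free vector fields on $\mathbb R^n$ all of whose orbits are dense.

## 1. Introduction

A homeomorphism or flow is *minimal* if every two-sided orbit is dense. Equivalently, it has no closed invariant set other than the empty set and the whole space.

Akin and Auslander [AA] study recurrence on locally compact spaces, such as vector spaces and their open subsets, by means of compactifications built from Lyapunov functions. At one extreme of their theory are the parallelizable flows, which have no recurrence. At the other are the minimal systems. For these, all Lyapunov functions are constant, and the only Lyapunov compactification adds a single fixed point at infinity.

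Whether this second extreme occurs on a vector space is a question going back to Ulam's Problem 115 in the Scottish Book [M]. In the form studied in [LY] and [HLR], it reads:

> Does $\mathbb R^n$, or $\mathbb R^n$ with finitely many points removed, admit a minimal homeomorphism?

Two-sided orbits are essential here. By a theorem of Gottschalk [G], no homeomorphism of a noncompact locally compact space has all forward orbits dense.

### Previous results

- Besicovitch [Bes] constructed a homeomorphism of the plane with a dense orbit. Every connected manifold of dimension at least three has a flow with a dense orbit; see Jiménez López and Soler López [JS].
- The plane has no minimal homeomorphism; see Brechner and Mauldin [BM]. Le Calvez and Yoccoz [LY] proved that $S^2$ minus a finite set has none.
- Hernández-Corbato, Le Calvez and Ruiz del Portal [HLR] proved that $\mathbb R^3$ has no orientation-reversing minimal homeomorphism.
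- Fathi and Herman [FH] constructed minimal diffeomorphisms on closed connected manifolds with a locally free circle action, including the odd-dimensional spheres. They obtained minimal flows from locally free actions of the two-torus.
- Minimal flows on many noncompact surfaces of positive genus were constructed by Benière and by Espín Buendía, Peralta-Salas and Soler López; see [EPS].

To my knowledge, no minimal homeomorphism of $\mathbb R^n$ or $\mathbb R^n\setminus\{0\}$ was known for any $n\geq1$, and no minimal flow on either space was known for any $n\ge2$.

### New results

Throughout, smooth means $C^\infty$.

**Theorem A.** *For every $n\ge3$ there is a minimal smooth diffeomorphism of $\mathbb R^n$ that preserves orientation and Lebesgue measure.*

**Theorem B.** *For every $n\ge4$ there is a complete smooth divergence-free vector field on $\mathbb R^n$ whose flow is minimal. Its time-$t$ map is minimal for a residual set of $t\in\mathbb R$.*

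We can also prescribe the set at infinity and obtain a smooth compactification.

**Theorem C.** *Let $n\ge3$, and let $F$ be a nonempty closed proper subset of a great subsphere $S^{n-2}\subset S^n$. There is a smooth diffeomorphism of $S^n$, isotopic to the identity, that fixes $F$ pointwise and has all other orbits dense. If $n\ge4$, it can be chosen to be the time-one map of a smooth flow whose set of stationary points is $F$.*

A diffeomorphism of $S^n$ moves any finite set into $S^{n-2}$. Theorem C, together with [LY] and the elementary case $n=1$, therefore gives the complete answer to the question above.

**Corollary D.** *Let $n\geq1$ and let $E\subset\mathbb R^n$ be finite, possibly empty. Then $\mathbb R^n\setminus E$ admits a minimal homeomorphism if and only if $n\ge3$.*

We do not decide whether $\mathbb R^3$ admits a minimal *flow*.

### Method

Everything follows from one approximation theorem, Theorem 3.1. Take a linear flow on $S^3$ and an arc $I$ transverse to its invariant tori. Lift the flow to $(S^3\setminus I)\times S^1$, allowing the speed in the circle direction to be arbitrarily singular along $I$. We show that the lift can be made minimal by a perturbation that decays as fast as we wish towards $I$.

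If the speed in the circle direction tends to infinity at one point of $I$, the return map has a fixed point there. This gives $\mathbb R^3$. If the singularity comes from the Hopf bundle over $S^3\setminus\partial I\cong S^2\times\mathbb R$, we obtain a minimal flow on $S^3\times\mathbb R$. Repeatedly taking Hopf bundles and deleting sets that each orbit meets at most once then gives all higher dimensions.

The approximation uses the conjugation method of Anosov and Katok [AK] and Fathi and Herman [FH]. Creating fixed points by slowing a flow is Beck's device [Bec], used in [AA, §5] to stop a system at infinity. Lemma 5.1 is a noncompact form of Furstenberg's argument for circle extensions [F]. The category argument in Lemma 5.4 goes back to Oxtoby and Ulam [OU].

Beyond standard facts, the proofs of Theorems A–C use only the following special case of a theorem of Greene and Shiohama [GS].

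**(GS)** *If $n\ge2$, every positive smooth volume form on $\mathbb R^n$ with infinite total volume is carried to the Lebesgue volume form by a diffeomorphism of $\mathbb R^n$.*

## 2. Two topologies on vector fields

Vector fields are smooth but need not be complete. An *orbit* is the image of a maximal integral curve, and a vector field is *minimal* if all its orbits are dense. Multiplying a field $X$ by a positive function $\rho$ does not change its orbits. If $X$ preserves a volume form $\mu$, then $\rho X$ preserves $\mu/\rho$.

The *weak topology* on the vector fields of a manifold $M$ is that of $C^\infty$ convergence on compact sets. It is completely metrizable. For open $U\subset M$, the set of pairs $(X,y)$ such that the $X$-orbit of $y$ meets $U$ is open, by continuous dependence of solutions. Hence, for compact $K$, the set
$$
\mathcal O(K,U)=\{X:\text{ every orbit of }X\text{ that meets }K\text{ meets }U\}
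$$
is weakly open.

The *fine topology* has as basic neighbourhoods of $X$ the sets
$$
\{X':\ \|X'-X\|_{C^{n_j}(K_j)}\le\varepsilon_j\ \text{ for all }j\}.
$$
Here $(K_j)$ is a locally finite sequence of compact sets, the integers $n_j\geq0$ and the numbers $\varepsilon_j>0$ are arbitrary, and the norms come from a Riemannian metric. This topology is finer than the weak one, and its basic neighbourhoods are weakly closed. We use three elementary facts.

**(T1)** Diffeomorphisms of $M$ act by homeomorphisms of the fine topology. For a one-form $\alpha$, the map $X\mapsto X/\alpha(X)$ is finely continuous on the finely open set $\{\alpha(X)>0\}$.

**(T2)** If $X_j\to X$ weakly and all $X_j$ equal $X$ outside one compact set, then $X_j\to X$ finely.

**(T3)** Let $M$ be open in a manifold $P$ and let $X$ be a vector field on $P$. Every field in some fine neighbourhood of $X|_M$, when extended by $X$ on $P\setminus M$, is smooth on $P$.

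The first two are checked on one $K_j$ at a time, using local finiteness. For the third, take a locally finite partition of unity $(\psi_j)$ on $M$ with compact supports. The conditions $\|\psi_j(X'-X)\|_{C^j(P)}\le2^{-j}$ hold on a fine neighbourhood of $X|_M$, and they make $\sum_j\psi_j(X'-X)$ converge in $C^\infty(P)$.

## 3. The approximation theorem

Let $\mathbb T=\mathbb R/\mathbb Z$. Write the points of $S^3\subset\mathbb C^2$ as
$$
(z_1,z_2)=\big(\sqrt{1-r}\,e^{2\pi i x_1},\ \sqrt r\,e^{2\pi i x_2}\big),\qquad r\in[0,1],\quad x=(x_1,x_2)\in\mathbb T^2 .
$$
The normalized round volume is $dr\,dx_1\,dx_2$. The sets $T_c=\{r=c\}$ are tori for $0<c<1$. The circles $T_0$ and $T_1$ are called the *axes*. Put
$$
I=\{\tfrac13\le r\le\tfrac23,\ x=0\},\qquad \Omega=S^3\setminus I,\qquad M=\Omega\times\mathbb T .
$$
Thus $I$ is a closed arc of a great circle. Let $s$ be the last coordinate on $M$, and set
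$$
\mu=dr\,dx_1\,dx_2\,ds,\qquad \Gamma_0=T_0\times\mathbb T,\qquad\Gamma_1=T_1\times\mathbb T .
$$

For $\omega\in(0,\infty)^2$, the field $Y_\omega=\omega_1\partial_{x_1}+\omega_2\partial_{x_2}$ is smooth and nowhere zero on $S^3$. A *model* is a vector field on $M$ of the form
$$
X_{\omega,a}=Y_\omega+a\,\partial_s ,
$$
where $a\in C^\infty(\Omega)$ equals a constant $a_0$ near $T_0$ and a constant $a_1$ near $T_1$. No condition is imposed on $a$ near $I$. Models preserve $\mu$.

**Theorem 3.1.** *Every fine neighbourhood of a model contains a minimal vector field on $M$ that preserves $\mu$.*

Let $\mathcal D$ be the group of diffeomorphisms of $M$ preserving $\mu$. Call a field *tame* if it equals $H_*X$ for some $H\in\mathcal D$ and some model $X$.

Given a nonempty open set $U$, we will approximate any tame field by tame fields all of whose orbits meet $U$. We first move the two invariant tori $\Gamma_0,\Gamma_1$ so that they meet $U$. We then make every other orbit pass close to one of them.

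### 3.1. Two families of conjugacies

A *base map* is a volume-preserving diffeomorphism $g$ of $S^3$ that fixes $I$ pointwise and is the identity near the axes. We identify it with $g\times\mathrm{id}\in\mathcal D$. Then
$$
g_*X_{\omega,\,a\circ g}=g_*Y_\omega+a\,\partial_s. \tag{1}
$$

**Lemma 3.2.** *Fix $\omega$. For $\omega'$ near $\omega$ there are base maps $k_{\omega'}$, preserving $r$ and supported in $\{\frac14<r<\frac34\}$, with the following properties. The fields $(k_{\omega'})_*Y_{\omega'}$ equal $Y_\omega$ on a fixed neighbourhood of $I$, and they converge to $Y_\omega$ in $C^\infty(S^3)$ as $\omega'\to\omega$.*

*Proof.* The map $B\mapsto e^{-B}\omega$ from $\mathfrak{sl}_2(\mathbb R)$ to $\mathbb R^2$ is a submersion at $0$. So we can choose $B=B(\omega')$ with $e^B\omega'=\omega$ and $B\to0$ as $\omega'\to\omega$. Let $Q_B(x)$ be the quadratic Hamiltonian of the linear field $x\mapsto Bx$.

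Fix a smooth function $\beta(r,x)$, supported in $\{\frac14<r<\frac34,\ |x|<\frac14\}$ and equal to $1$ near $I$. On each torus $T_r$, let $k_{\omega'}$ be the time-one map of the Hamiltonian $\beta(r,\cdot)Q_B$. This defines a base map, which tends to the identity in $C^\infty$ as $B\to0$. For small $B$, its inverse is $(r,x)\mapsto(r,e^{-B}x)$ on a fixed neighbourhood of $I$. The assertions follow. ∎

By (1) and (T2),
$$
(k_{\omega'})_*X_{\omega',\,a\circ k_{\omega'}}\longrightarrow X_{\omega,a}\quad\text{finely as }\omega'\to\omega. \tag{2}
$$

Call $\omega$ *rational* if $\omega_1/\omega_2\in\mathbb Q$. In that case a change of coordinates $x\mapsto(\theta,\tau)$ in $SL_2(\mathbb Z)$ gives $Y_\omega=\lambda\partial_\tau$ with $\lambda>0$. The arc $I$ lies in $\{\theta=\tau=0\}$.

An *annulus map* is a compactly supported diffeomorphism of $(0,1)\times\mathbb T$ that preserves $dr\,d\theta$ and fixes $[\frac13,\frac23]\times\{0\}$ pointwise. Leaving $\tau$ unchanged, we regard it as a base map. It then preserves $Y_\omega$.

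**Lemma 3.3.** *Let $\theta_0\in\mathbb T\setminus\{0\}$ and $\varepsilon>0$. Let $r_1,r_2$ lie in an open interval $J\subset(0,1)$. There is an annulus map, supported in $J\times(\theta_0-\varepsilon,\theta_0+\varepsilon)$, that maps the segment $\{\theta=\theta_0\}$ increasingly onto itself and sends $(r_1,\theta_0)$ to $(r_2,\theta_0)$.*

*Proof.* Take $b\in C_c^\infty(J)$ equal to $1$ between $r_1$ and $r_2$. Take $\kappa$ supported in $(\theta_0-\varepsilon,\theta_0+\varepsilon)\setminus\{0\}$, with $\kappa(\theta_0)=0$ and $\kappa'(\theta_0)=1$. Use the time-$(r_2-r_1)$ map of the divergence-free field $b(r)\kappa'(\theta)\partial_r-b'(r)\kappa(\theta)\partial_\theta$. ∎

### 3.2. Moving the two invariant tori

**Lemma 3.4.** *Let $X$ be a model, let $U\subset M$ be nonempty and open, and let $i\in\{0,1\}$. Then $X$ lies in the fine closure of the set of fields $H_*X'$, where $X'$ is a model and $H\in\mathcal D$ satisfies*
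$$
H(\Gamma_i)\cap U\neq\emptyset,\qquad H(\Gamma_{1-i})=\Gamma_{1-i}.
$$

*Proof.* Interchanging $z_1$ and $z_2$ preserves $I$, $\mu$ and the class of models, so we may take $i=0$. Call a pair $(X,U)$, with $X$ any vector field, *solvable* if the conclusion holds. We have three rules.

- **(R1)** If $G\in\mathcal D$ preserves $\Gamma_1$ and $(X,G^{-1}U)$ is solvable, then $(G_*X,U)$ is solvable. This follows from (T1).
- **(R2)** For fixed $U$, solvability passes to fine limits.
- **(R3)** If $(X_{\omega',a\circ k_{\omega'}},k_{\omega'}^{-1}U)$ is solvable for a sequence $\omega'\to\omega$, then so is $(X_{\omega,a},U)$. This follows from (R1), (R2) and (2).

The substitution in (R3) changes neither $a$ nor $U$ in $\{r\le\frac14\}$.

Write $X=X_{\omega,a}$. For $r\le\frac14$, let $\bar a(r)$ be the mean of $a$ over $T_r$. We treat three cases of increasing generality. In the first two there is a number $r_*\in(0,\frac14)$, and $\eta(r)$ denotes a smooth function equal to $1$ on $[0,r_*]$ and supported in $[0,\frac14)$.

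**Case 1: $U$ meets $\{r<r_*\}$, and $a=a_0$ on $\{r<r_*\}$.**

Suppose first that
$$
(\omega_1,\omega_2,a_0)=\lambda(p,q,l),\qquad \lambda>0,\quad p,q,l\in\mathbb Z,\quad\gcd(p,l)=1. \tag{3}
$$
On the connected open set $N=\{r<r_*\}\subset M$, the field $X/\lambda$ generates the circle action
$$
t\cdot(x_1,z_2,s)=(x_1+pt,\ e^{2\pi iqt}z_2,\ s+lt).
$$
This action is free because $\gcd(p,l)=1$. Its quotient $Q$ is a connected three-manifold, and $\iota_X\mu$ descends to a volume form on $Q$.

Compactly supported divergence-free fields on $Q$ span every tangent space. The group generated by their flows therefore has open orbits, so it is transitive on $Q$. Using a connection, each such field lifts to a compactly supported field on $N$ commuting with $X$. The lift preserves $X$ and $\iota_X\mu$, and hence preserves $\mu$.

Composing flows of these lifts gives $H\in\mathcal D$, supported in $N$, such that $H_*X=X$ and $H$ takes a circle orbit in $\Gamma_0$ onto a circle orbit meeting $U$. So $(X,U)$ is solvable.

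Triples of the form (3) are dense. Indeed, given $(\omega_1,\omega_2,a_0)$, take a large prime $p$ and put $\lambda=\omega_1/p$. Then choose integers $q$ and $l$ within $1$ of $\omega_2/\lambda$ and $a_0/\lambda$ respectively, with $p\nmid l$.

For general $(\omega,a_0)$, choose triples $(\omega',a_0')\to(\omega,a_0)$ of the form (3). Put $a'=a+(a_0'-a_0)\eta(r)$ and $k=k_{\omega'}$. We have just shown that $(X_{\omega',a'\circ k},k^{-1}U)$ is solvable. Since $k_*X_{\omega',a'\circ k}\to X$ finely, (R1) and (R2) complete this case.

**Case 2: $U$ meets $\{r<r_*\}$, and $\bar a(r)=a_0$ for $r<r_*$.**

By (R3) we may assume that $\omega$ is Diophantine: $|j\cdot\omega|\ge\gamma|j|^{-2}$ for some $\gamma>0$ and all $j\in\mathbb Z^2\setminus\{0\}$. The function $b=\eta(r)\,(a-\bar a(r))$ is supported in a compact subset of $\{0<r<\frac14\}$ and has mean zero on every torus. If $b_j(r)$ are its Fourier coefficients, then
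$$
w(r,x)=\sum_{j\ne0}\frac{b_j(r)}{2\pi i\,j\cdot\omega}\,e^{2\pi i\,j\cdot x}
$$
is real and smooth, vanishes near the axes, and satisfies $Y_\omega w=b$.

The map $G(y,s)=(y,s+w(y))$ lies in $\mathcal D$, preserves $r$, and satisfies $G_*X_{\omega,a-b}=X$. Since $a-b=a_0$ on $\{r<r_*\}$, Case 1 applies to $(X_{\omega,a-b},G^{-1}U)$. Now use (R1).

**Case 3: the general case.**

We pull a point of $U$ close to $\Gamma_0$ through a thin sector. We then correct the small change in the means of $a$ exactly, by a second conjugacy.

By (R3) we may assume that $\omega$ is rational, and we use the coordinates $(r,\theta,\tau)$. Choose a point of $U$ with $(r,\theta)=(r_0,\theta_0)$, where $0<r_0<1$ and $\theta_0\ne0$. Choose $\delta>0$ such that $6\delta<\min(r_0,\frac14)$ and $a=a_0$ on $\{r\le6\delta\}$. Fix an open arc $E\subset\mathbb T$ with $\theta_0\notin\overline E$, and put $R=(\delta,5\delta)\times E$.

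Take $\beta\in C_c^\infty(0,6\delta)$ equal to $1$ on $[\delta,5\delta]$, and $e\in C^\infty(\mathbb T)$ with mean zero and equal to $1$ on $E$. By (T2) and (R2), it suffices to treat $a+c\,\beta(r)e(\theta)$ for each $c>0$. Rename this function $a$. Thus $c>0$ is now fixed, and
$$
\bar a(r)=a_0\ \text{ for }r\le6\delta,\qquad a=a_0+c\ \text{ whenever }(r,\theta)\in R. \tag{4}
$$

Let $\varepsilon>0$ be so small that $[\theta_0-\varepsilon,\theta_0+\varepsilon]$ misses $\overline E\cup\{0\}$. Lemma 3.3 gives an annulus map $g$, supported in $(2\delta,1)\times(\theta_0-\varepsilon,\theta_0+\varepsilon)$, with $g(3\delta,\theta_0)=(r_0,\theta_0)$. For $0<r\le6\delta$ define
$$
A(r,\theta)=\int_{\mathbb T}a\big(g(r,\theta),\tau\big)\,d\tau-a_0,\qquad m(r)=\int_{\mathbb T}A(r,\theta)\,d\theta .
$$
By (4), $A=c$ on $R$ and $m=0$ on $(0,2\delta]$.

The closure in $S^3$ of the sector $\{|\theta-\theta_0|\le\varepsilon\}$ misses $I$. Hence $|a|\le C$ on this sector, with $C$ independent of $\varepsilon$ as $\varepsilon$ decreases. The map $g$ preserves the sector and is the identity outside it. So (4) gives $|m|\le4C\varepsilon$.

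Fix a smooth function $\chi$ equal to $1$ on $[0,4\delta]$ and supported in $[0,5\delta)$. Fix $\xi\in C_c^\infty(E)$ with $\int\xi=1$. Both are independent of $\varepsilon$. Put
$$
\sigma(r)=\frac{\chi(r)}c\int_0^r m(t)\,dt,\qquad \nu(r,\theta)=1-\sigma'(r)\xi(\theta).
$$
Then $\sigma$ is compactly supported in $(\delta,5\delta)$, and $\sup|\sigma'|=O(\varepsilon)$. Fix $\varepsilon$ so small that $\nu>0$. Then also $1-\sigma'(r)=\int\nu(r,\theta)\,d\theta>0$. Since $A=c$ on $R$,
$$
\int_{\mathbb T}A(r,\theta)\,\nu(r,\theta)\,d\theta=m(r)-c\,\sigma'(r)=0\qquad\text{for }r\le4\delta. \tag{5}
$$

Define two diffeomorphisms of the annulus by
$$
\Phi(r,\theta)=\big(r-\sigma(r)\xi(\theta),\ \theta\big),\qquad
\Psi(r,\theta)=\Big(r-\sigma(r),\ \frac1{1-\sigma'(r)}\int_0^\theta\nu(r,t)\,dt\Big).
$$
Both are supported in $\{\delta<r<5\delta\}$, and both have Jacobian $\nu$. Hence $G=\Phi\circ\Psi^{-1}$ is an annulus map. The map $\Phi$ is supported in $R$, where $A$ is constant, so $A\circ G=A\circ\Psi^{-1}$. For $r\le4\delta$, a change of variable and (5) give
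$$
\int_{\mathbb T}(A\circ G)\big(r-\sigma(r),\theta'\big)\,d\theta'=\frac1{1-\sigma'(r)}\int_{\mathbb T}A(r,\theta)\nu(r,\theta)\,d\theta=0 .
$$

Put $h=g\circ G$ and $r_*=4\delta-\sigma(4\delta)\in(\delta,5\delta)$. We have shown that $a\circ h$ has mean $a_0$ on $T_r$ for every $r<r_*$. Moreover, $h^{-1}(r_0,\theta_0)=\Psi(3\delta,\theta_0)$ has first coordinate $3\delta-\sigma(3\delta)<r_*$. So Case 2 applies to $(X_{\omega,a\circ h},h^{-1}U)$. Since $h_*X_{\omega,a\circ h}=X_{\omega,a}$, rule (R1) finishes the proof. ∎

### 3.3. Making every orbit meet an open set

Let $\mathcal G(U)$ be the set of tame fields all of whose orbits meet $U$. Note that
$$
H_*\,\mathcal G(H^{-1}U)=\mathcal G(U)\qquad\text{for }H\in\mathcal D. \tag{6}
$$

**Lemma 3.5.** *If the open set $U$ meets both $\Gamma_0$ and $\Gamma_1$, then every model lies in the fine closure of $\mathcal G(U)$.*

*Proof.* Let $X=X_{\omega,a}$. The maps $k_{\omega'}$ fix $\Gamma_0$ and $\Gamma_1$, so by (2), (6) and (T1) we may assume that $\omega$ is rational. By adding to $a$ small multiples of cutoff functions near the axes, we may also assume that $a_0/\omega_1$ and $a_1/\omega_2$ are irrational.

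Then $X$ restricts to irrational linear flows on the two-tori $\Gamma_0$ and $\Gamma_1$. Every orbit in these tori meets $U$. By openness and compactness, there is $\delta\in(0,\frac18)$ such that
$$
X\in\mathcal O(K,U),\qquad\text{where } K=\{r\le2\delta\}\cup\{r\ge1-2\delta\}\subset M .
$$

By Lemma 3.3 there is an annulus map $g$ that fixes $\{\theta=0\}$ pointwise, maps $\{\theta=\frac12\}$ increasingly onto itself, and sends $(1-\delta,\frac12)$ to $(\delta,\frac12)$. Each torus $g(T_c)$, $0<c<1$, meets $\{r<2\delta\}\cup\{r>1-2\delta\}$. To see this, use the points with $\theta=\frac12$ when $c\le1-\delta$, and those with $\theta=0$ otherwise.

For $\omega'$ near $\omega$ with irrational slope, put
$$
Y'=g_*(k_{\omega'})_*Y_{\omega'},\qquad X'=Y'+a\,\partial_s .
$$
By (1), $X'$ is tame. Since $g_*Y_\omega=Y_\omega$, Lemma 3.2 and (T2) show that $X'\to X$ finely as $\omega'\to\omega$. In particular, $X'\in\mathcal O(K,U)$ for $\omega'$ close to $\omega$. It remains to show that every orbit of $X'$ meets $K$.

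An orbit of $X'$ projects onto an orbit of $Y'|_\Omega$. The latter is an axis, in which case we are done, or it lies in a torus $g(T_c)$. On that torus $Y'$ is conjugate to an irrational linear flow. The torus meets $I$ in at most one point, because $T_c$ does and $g(I)=I$. So the orbit of $Y'|_\Omega$ contains an entire half-orbit of the irrational flow and is dense in $g(T_c)$. It therefore enters $\{r<2\delta\}\cup\{r>1-2\delta\}$. ∎

**Lemma 3.6.** *For every nonempty open $U\subset M$, every tame field lies in the fine closure of $\mathcal G(U)$.*

*Proof.* By (6) and (T1) it suffices to treat models. By Lemma 3.4 with $i=0$, and (6), it suffices to treat the case where $U$ meets $\Gamma_0$. Now apply Lemma 3.4 with $i=1$. It approximates the model by fields $H_*X'$ such that $H^{-1}U$ meets both $\Gamma_0$ and $\Gamma_1$. By Lemma 3.5 and (6), each of these fields lies in the fine closure of $\mathcal G(U)$. ∎

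### 3.4. Proof of Theorem 3.1

Let $X_0$ be a model and $\mathcal N_0$ a basic fine neighbourhood of it. Fix a complete metric for the weak topology. Let $(K_j,U_j)_{j\ge1}$ list all pairs consisting of a member of a compact exhaustion of $M$ and a member of a countable base of nonempty open sets.

We construct tame fields $X_j$ and weakly closed fine neighbourhoods $\mathcal N_j$ of $X_j$ such that
$$
\mathcal N_j\subset\mathcal N_{j-1}\cap\mathcal O(K_j,U_j),\qquad\operatorname{diam}\mathcal N_j\le2^{-j}.
$$
Given $X_{j-1}$ and $\mathcal N_{j-1}$, Lemma 3.6 provides $X_j\in\mathcal G(U_j)$ in the fine interior of $\mathcal N_{j-1}$. Let $\mathcal N_j$ be the intersection of $\mathcal N_{j-1}$ with a sufficiently small closed metric ball about $X_j$ contained in $\mathcal O(K_j,U_j)$.

The fields $X_j$ converge weakly to a field $X_\infty\in\bigcap_j\mathcal N_j$. It preserves $\mu$, because every $X_j$ does. It belongs to every $\mathcal O(K_j,U_j)$, so all its orbits are dense. ∎

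## 4. Dimension three

**Proof of Theorem C for $n=3$.** The set $F$ lies in a closed arc of a great circle. After a Möbius transformation we may assume that $F\subset I$. Choose a smooth function $\rho\ge0$ on $S^3$ with zero set $F$ and with $\rho=1$ near the axes. Fix any $\omega$ and consider the model
$$
X=Y_\omega+\rho^{-1}\partial_s .
$$
It extends smoothly to $(S^3\setminus F)\times\mathbb T$. The field $X/ds(X)=\rho Y_\omega+\partial_s$ extends smoothly to $S^3\times\mathbb T$.

By Theorem 3.1, (T1) and (T3), there is a minimal field $X'$ on $M$, preserving $\mu$, such that:

1. $X'$ extends smoothly to $(S^3\setminus F)\times\mathbb T$, and $ds(X')\ge\frac1{2\rho}$;
2. $Z=X'/ds(X')$ extends smoothly to $S^3\times\mathbb T$, with $Z=\rho Y_\omega+\partial_s$ on $I\times\mathbb T$.

Since $ds(Z)=1$, the flow of $Z$ takes $(y,0)$ to $(f_t(y),t)$ for a smooth isotopy $f_t$ of $S^3$. Put $f=f_1$. On $F\times\mathbb T$ we have $Z=\partial_s$, so $f$ fixes $F$ pointwise.

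Let $y\notin F$. The $Z$-orbit of $(y,0)$ meets $M$. This is clear if $y\notin I$. If $y\in I$, it follows from $dx_1(Z)=\rho(y)\omega_1>0$ at $(y,0)$. The $Z$-orbit therefore contains an orbit of $X'|_M$, and so it is dense in $S^3\times\mathbb T$.

For nonempty open $V\subset S^3$, this orbit meets the open set obtained by flowing $V\times\{0\}$ for times $|t|<\frac12$. Hence it meets $V\times\{0\}$, necessarily at an integer time. Thus the $f$-orbit of $y$ is dense. ∎

**Proof of Theorem A for $n=3$.** In the construction above take $F=\{p\}$, and $\rho=\operatorname{dist}(\cdot,p)^4$ near $p$. By continuity, $X'$ preserves $\mu$ on all of $(S^3\setminus\{p\})\times\mathbb T$. So $\iota_{X'}\mu$ is closed. It is annihilated by $Z$, and hence preserved by the flow of $Z$. Restricting it to $\{s=0\}$, we see that $f$ preserves the volume form
$$
ds(X')|_{s=0}\;dr\,dx_1\,dx_2
$$
on $S^3\setminus\{p\}\cong\mathbb R^3$. Its total volume is at least $\int_{S^3}\frac1{2\rho}=\infty$. By (GS), the restriction of $f$ is conjugate to a diffeomorphism of $\mathbb R^3$ preserving the Lebesgue volume form. ∎

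## 5. Dimension at least four

### 5.1. Admissible pairs

Let $N$ be a connected manifold of dimension at least three. Let $W\subset N$ be a submanifold of codimension two that is closed as a subset. Call $(N,W)$ *admissible* if there is a vector field $X$ on $N$ that

- preserves a volume form,
- is nowhere tangent to $W$, and
- is minimal on $N\setminus W$.

Suppose this holds and $F\subset W$ is closed. Every orbit of $X|_{N\setminus F}$ contains a point outside $W$, and so contains an orbit of $X|_{N\setminus W}$. Therefore
$$
X\text{ is minimal on }N\setminus F\text{ for every closed }F\subset W. \tag{7}
$$
The pair $(N\setminus F,W\setminus F)$ is again admissible. By (7), so is $(N,W')$ for any component $W'$ of $W$.

**Lemma 5.1.** *Let $\pi:P\to N$ be a principal circle bundle over a manifold, with $P$ simply connected. A flow on $P$ that commutes with the circle action and covers a minimal flow on $N$ is minimal.*

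*Proof.* The map $\pi$ is proper, hence closed. So every nonempty closed invariant subset of $P$ projects onto $N$.

Let $A$ be the orbit closure of a point $y$. The set $H=\{h\in\mathbb T:hA\subset A\}$ is a closed subsemigroup of the compact group $\mathbb T$, hence a subgroup. Thus $hA=A$ for $h\in H$. Any nonempty closed invariant set $B\subset A$ contains a point $hy$. Then $hA\subset B\subset A$, so $h\in H$ and $B=A$. Hence $A$ is a minimal set.

It follows that each translate $hA$ equals $A$ or is disjoint from it. Thus $A$ meets each fibre in exactly one $H$-orbit.

If $H$ were finite, then $A/H\to N$ would be a closed continuous bijection. Its inverse would be a continuous section of the principal circle bundle $P/H\to N$, giving $P/H\cong N\times\mathbb T$. This is impossible, since $\pi_1(P/H)\cong H$ would be finite. Therefore $H=\mathbb T$ and $A=P$. ∎

**Lemma 5.2.** *Let $(N,W)$ be admissible and let $\pi:P\to N$ be a principal circle bundle with $P$ simply connected. Then $(P,\pi^{-1}W)$ is admissible.*

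*Proof.* Take $X$ as in the definition. After multiplying by a positive function, we may assume it is complete. Let $\mu_N$ be an invariant volume form. Let $\tilde X$ be the horizontal lift of $X$ for a connection form $\alpha$. It is complete, commutes with the circle action, preserves $\alpha\wedge\pi^*\mu_N$, and is nowhere tangent to $\pi^{-1}W$. By (7) and Lemma 5.1, it is minimal on $P$.

The times at which an integral curve of $X$ lies in $W$ form a closed discrete set. There is at most one such time. Otherwise the segment between two consecutive ones would be an orbit of $X|_{N\setminus W}$ contained in a compact smooth curve, and so would not be dense.

Consequently, for $w\in W$ both open half-orbits of $w$ are orbits of $X|_{N\setminus W}$. They are dense, so the forward and backward limit sets of $w$ are nonempty. Since $\pi$ is proper, the same holds for every $y\in\pi^{-1}(w)$. The limit sets of $y$ are closed and invariant, so both equal $P$.

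Every orbit of $\tilde X$ restricted to $P\setminus\pi^{-1}W$ is either a full orbit of $\tilde X$ or an open half-orbit of such a point $y$. In both cases it is dense. ∎

**Proposition 5.3.** *For every $n\ge4$, the pair $(\mathbb R^n,\mathbb R^{n-2})$ is admissible.*

*Proof.* Let $S^1\subset S^3$ be the fibre of the Hopf map $S^3\to S^2$ over a point $b$. It is a great circle. We first show by induction that
$$
(S^3\times\mathbb R^k,\ S^1\times\mathbb R^k)\quad\text{is admissible for every }k\ge1. \tag{8}
$$

*The case $k=1$.* Let $\partial I$ be the set of endpoints of the arc $I$ of Section 3. Stereographic projection from one endpoint takes the rest of $I$ to a ray. Using polar coordinates centred at the image of the other endpoint, we obtain a diffeomorphism of pairs
$$
(S^3\setminus\partial I,\ I\setminus\partial I)\cong(S^2\times\mathbb R,\ \{b\}\times\mathbb R).
$$
The Hopf map thus gives a principal circle bundle
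$$
\pi:P=S^3\times\mathbb R\longrightarrow S^3\setminus\partial I,\qquad W:=\pi^{-1}(I\setminus\partial I)=S^1\times\mathbb R .
$$
The set $\Omega\cong(S^2\setminus\{b\})\times\mathbb R$ is contractible. A trivialization over it identifies $P\setminus W$ with $M=\Omega\times\mathbb T$.

Choose a connection form $\alpha$ on $P$ that equals $ds$ over a neighbourhood of the axes. The volume form $\pi^*(dr\,dx_1\,dx_2)\wedge\alpha$ on $P$ restricts to $\mu$ on $M$. The horizontal lift $X$ of any $Y_\omega$ is smooth on $P$ and nowhere tangent to $W$. Its restriction to $M$ is a model, with $a=0$ near the axes.

By Theorem 3.1 and (T3), there is a smooth field on $P$ that equals $X$ on $W$ and is minimal and $\mu$-preserving on $M$. By continuity it preserves the volume form on $P$. This proves (8) for $k=1$.

*From $k$ to $k+1$.* Fix $e\in S^1$ and delete $\{e,-e\}\times\mathbb R^k$ from the pair (8). The result is an admissible pair diffeomorphic to
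$$
(S^2\times\mathbb R^{k+1},\ \{b,-b\}\times\mathbb R^{k+1}).
$$
Keeping one component of the submanifold, we see that $(S^2\times\mathbb R^{k+1},\{b\}\times\mathbb R^{k+1})$ is admissible. Lemma 5.2, applied to the Hopf bundle $S^3\times\mathbb R^{k+1}\to S^2\times\mathbb R^{k+1}$, gives (8) for $k+1$.

Finally, delete only $\{e\}\times\mathbb R^k$ from the pair (8). Stereographic projection from $e$ identifies the resulting admissible pair with $(\mathbb R^{k+3},\mathbb R^{k+1})$. ∎

### 5.2. Completion of the proofs

**Lemma 5.4.** *Let $\phi$ be a minimal smooth flow on a manifold $N$ of dimension at least two. Then $\phi^t$ is minimal for a residual set of $t\in\mathbb R$.*

*Proof.* Fix $y\in N$. For nonempty open $U$, the set $E_U=\{u:\phi^u(y)\in U\}$ is open. It is unbounded, because the orbit is dense while its compact segments are nowhere dense. The integer multiples of any nonempty open interval cover the complement of a bounded set. Hence $\bigcup_{j\in\mathbb Z\setminus\{0\}}j^{-1}E_U$ is open and dense in $\mathbb R$. Intersecting over a countable base, we find that $y$ has a dense $\phi^t$-orbit for a residual set of $t$.

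Take such a $t$, which is necessarily nonzero. Let $A$ be a nonempty closed set with $\phi^t(A)=A$. The set $\bigcup_{0\le u\le|t|}\phi^u(A)$ is closed and invariant under the flow, so it equals $N$. Hence $A$ contains a point $\phi^{-u}(y)$. This point has a dense $\phi^t$-orbit, so $A=N$. ∎

Now let $n\ge4$, and let $X$ be a vector field on $\mathbb R^n$ given by Proposition 5.3. It preserves a volume form $v\,dx$ with $v>0$, and it is minimal on $\mathbb R^n$ by (7).

**Proof of Theorem B, and of Theorem A for $n\ge4$.** Choose a smooth function $\rho>0$ with $\rho\le v$ and $\rho|X|\le1$. The field $\rho X$ is bounded, hence complete, and it is minimal. It preserves $(v/\rho)\,dx$, which has infinite total volume. By (GS) it is conjugate to a complete minimal field preserving the Lebesgue volume form. Lemma 5.4 gives the statement on time-$t$ maps, and hence Theorem A. ∎

**Proof of Theorem C for $n\ge4$.** Stereographic projection from a point of $F$ identifies $S^n\setminus F$ with the complement in $\mathbb R^n$ of a closed subset of $\mathbb R^{n-2}$. By (7), $X$ is minimal on $S^n\setminus F$.

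Take a locally finite partition of unity $(\psi_j)$ on $S^n\setminus F$ with compact supports. Choose $\varepsilon_j>0$ with $\|\varepsilon_j\psi_jX\|_{C^j(S^n)}\le2^{-j}$. Then $\sum_j\varepsilon_j\psi_jX$ is a smooth field on $S^n$. It vanishes on $F$ and is a positive multiple of $X$ elsewhere. Its flow has stationary set $F$ and is minimal on $S^n\setminus F$. By Lemma 5.4, after multiplying the field by a suitable positive constant, its time-one map is minimal on $S^n\setminus F$ as well. Since $F$ is nowhere dense, all orbits outside $F$ are dense in $S^n$. ∎
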